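\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bV}{\mathbf V}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
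\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title{On Galois representations of bounded ramification depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a $p$-adic field, $p>2$. We determine, in every dimension, the representations of the Galois group of $K$ over $\BF_q[[T]]$ which are trivial on some higher ramification group. They are the points in the special fibers of finitely many crystalline deformation rings. The proof rests on a converse to Fontaine's ramification bound: all Galois modules of given exponent and given depth extend to finite flat group schemes over one and the same finite extension of $K$. As an application, we prove that two-dimensional deformation rings of bounded depth over totally real fields are finite, for $p\geq 11$ and residual representations with large image and arbitrary parity.
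\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History of the problem}
A representation of the Galois group $G_K$ of a local field has \emph{depth $\leq v$} if the ramification groups $G_K^t$ in the upper numbering act trivially for all $t>v$. For $p$-adic representations of a $p$-adic field, the meaning of this condition has been known since Sen \cite{Sen}: the depth is finite if and only if inertia has finite image.

With coefficients of characteristic $p$ the situation is different. Fontaine \cite{Fo85} bounded the depth of a finite flat group scheme in terms of its exponent, independently of its order. Caruso and Liu \cite{CL} extended this to torsion semi-stable representations. Hence crystalline deformation rings modulo $p$ carry representations of finite depth. Their inertia images are in general infinite, as one already sees from the flat deformation rings of Ramakrishna \cite{Ra}. This leads to the following \emph{local problem}: find all representations $G_K\to\GL_d(\BF_q[[T]])$ of finite depth.

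The problem has a global origin. Hajir and Maire \cite{HM} introduced the Galois groups of number fields with wild ramification of bounded depth. These govern towers of bounded root discriminant. By Sen's theorem, the unramified Fontaine--Mazur conjecture \cite{FM} predicts that their $p$-adic representations have finite image. Boston \cite{Bo} extended the unramified conjecture to coefficient rings such as $\BF_q[[T]]$. For such rings, bounded depth no longer reduces to the unramified case. One is thus led to the \emph{global problem}: are deformation rings of bounded depth finite over $\BZ_p$?

In the unramified case, Allen and Calegari \cite{A-C} proved finiteness under polarizability and large image hypotheses. Luo \cite{Luo} proved Boston's conjecture for odd two-dimensional representations of $G_\BQ$ and $p>2$. Odd two-dimensional deformations with prescribed potentially semi-stable conditions of regular weight are treated by Emerton, Gee, Pan and Zhu \cite{EGPZ}. In these works the condition at $p$ is either unramifiedness or a condition from $p$-adic Hodge theory.

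In the present paper we solve the local problem for all $K$ and all $d$, when $p>2$. We solve the global problem only in dimension two over totally real fields, under a large image hypothesis. In general we prove that it is equivalent to the corresponding problem for crystalline deformation rings.

\subsection{Global results}
Let $\CO$ be the ring of integers of a sufficiently large $p$-adic field, with uniformizer $\varpi$ and residue field $\BF$. Let $F$ be a number field and $S$ a finite set of places containing those above $p$ and $\infty$. Let
$$\bar\rho\colon G_{F,S}\longrightarrow\GL_d(\BF)$$
be absolutely irreducible, with universal deformation ring $R_S$. We denote by $R_S^v$ the largest quotient of $R_S$ over which the depth is $\leq v$ at all places above $p$.

\begin{theorem}\label{ThmA}
Let $F$ be totally real, $d=2$ and $p\geq 11$. Assume that the restriction of $\ad^0\bar\rho$ to $G_{F(\zeta_p)}$ is absolutely irreducible. Then $R_S^v$ is a finite $\CO$-module for every $v$.
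\end{theorem}

There is no hypothesis on $\bar\rho$ at the archimedean places or at $p$.

\begin{corollary}\label{CorA}
Keep the assumptions of Theorem \ref{ThmA}.
\begin{enumerate}
\item[(i)] If a deformation $G_{F,S}\to\GL_2(\BF[[T]])$ of $\bar\rho$ has infinite image, then the number fields cut out by its finite quotients have unbounded root discriminants.
\item[(ii)] Fix a finite extension of $F_w$ for each $w\mid p$, and a bounded interval. Only finitely many deformations $G_{F,S}\to\GL_2(\bar\BZ_p)$ of $\bar\rho$ become semi-stable over these extensions and have their Hodge--Tate weights in this interval.
\end{enumerate}
\end{corollary}

In (ii) the weights need not be regular. For arbitrary $F$ and $d$ we have the following statement. For a collection $\lambda=(\lambda_w)_{w\mid p}$ of Hodge types, let $R_S^\lambda$ be the quotient of $R_S$ defined by the local crystalline deformation rings of type $\lambda_w$.

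\begin{theorem}\label{ThmB}
The rings $R_S^v$ are finite over $\CO$ for all $v$ if and only if the rings $R_S^\lambda$ are finite over $\CO$ for all regular $\lambda$.
\end{theorem}

\subsection{Local results}
Let $K$ be a finite extension of $\BQ_p$. We call a finite $\BZ_p[G_K]$-module \emph{flat} if it is the generic fiber of a finite flat commutative group scheme over $O_K$. Our first result is a converse to Fontaine's bound.

\begin{theorem}\label{ThmC}
Given $n\geq1$ and $v\geq0$, there is a finite extension $K'/K$ such that every finite $\BZ/p^n[G_K]$-module of depth $\leq v$ is flat over $K'$.
\end{theorem}

The point is that $K'$ does not depend on the module, nor even on its rank. Applying the theorem to group algebras gives a characterization of the Galois extensions of finite depth. These are the extensions that are not deeply ramified in the sense of \cite{CG}.

\begin{corollary}\label{CorC}
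A Galois extension of $K$ has finite depth if and only if, for some finite extension $K'/K$, it lies in the field generated over $K'$ by the points of the finite flat commutative $O_{K'}$-group schemes killed by $p$.
\end{corollary}

Now let $\bar\rho\colon G_K\to\GL_d(\BF)$ be arbitrary, with universal framed deformation ring $R$. Let $R^v$ be its largest quotient of depth $\leq v$, and let $R^\lambda$ be its reduced $\CO$-flat crystalline quotient of Hodge type $\lambda$, cf.\ \cite{Ki08}. We consider the closed subsets
$$Z^v=\Spec R^v/\varpi,\qquad Z^\lambda=\Spec R^\lambda/\varpi$$
of $\Spec R/\varpi$. By Emerton and Gee \cite[Thm.~1.2.2]{EG}, there is a finite set $\Lambda=\Lambda(K,d)$ of regular Hodge types such that every $d$-dimensional representation of $G_K$ over $\bar\BF_p$ has a crystalline lift with type in $\Lambda$. We fix such a set.

A \emph{Barsotti--Tate family} is a representation on a finite free $\CO[[T]]$-module whose reductions modulo all open ideals are flat. Here is our main theorem.

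\begin{theorem}\label{ThmD}
There is a number $v_0=v_0(K,d)$ such that
$$Z^v=\bigcup_{\lambda\in\Lambda}Z^\lambda\qquad\text{for all } v\geq v_0 .$$
This set is non-empty and equidimensional of dimension $d^2+[K:\BQ_p]\,d(d-1)/2$. For a lift $\rho\colon G_K\to\GL_d(\BF[[T]])$ of $\bar\rho$, the following conditions are equivalent.
\begin{enumerate}
\item[(i)] $\rho$ has finite depth.
\item[(ii)] $\rho$ has depth $\leq v_0$.
\item[(iii)] After finite extensions of $K$ and of $\CO$, $\rho$ is the reduction modulo $\varpi$ of a Barsotti--Tate family.
\item[(iv)] $\rho$ factors through $R^\lambda$ for some $\lambda\in\Lambda$.
\end{enumerate}
\end{theorem}

In geometric terms, finite depth singles out the directions of the formal Emerton--Gee stack which lie in its underlying reduced algebraic stack. We also obtain a bound for local function fields, cf.\ Corollary \ref{closefields}.

Let us comment on the proof. A module of bounded depth has a Breuil--Kisin lattice whose height, measured in powers of $u$, is bounded independently of the rank. If we climb the Kummer tower of $K$, this height stays the same, while the degree of the Eisenstein polynomial grows. Eventually the zeros of the Frobenius determinant can be distributed among distinct roots of the Eisenstein polynomial, and this produces a Barsotti--Tate lifting.

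Several ingredients are borrowed. The lattice is a variant of Fontaine's maximal lattice \cite{Fo90}, and we estimate it by the standard trace argument of almost \'etale descent. Attaching elementary modifications to distinct embeddings is the idea behind the splitting models of Pappas and Rapoport \cite{PR}. The comparison with crystalline rings uses \cite{EG}. The use of $\ad^0$ to treat both parities follows Allen and Calegari \cite{A-C}.

\subsection{Layout of the paper}
Section \ref{s:back} recalls the facts we need on ramification and on Breuil--Kisin modules. In section \ref{s:latt} we construct the lattices and prove Theorem \ref{ThmC}. In section \ref{s:BT} we construct Barsotti--Tate liftings. Theorem \ref{ThmD} is proved in section \ref{s:def}, and the global results in section \ref{s:glob}.

\subsection{Notation}
\noindent$\bullet$ Throughout, $p>2$. All representations are continuous, and all depth bounds are $\geq0$.

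\noindent$\bullet$ The field $K$ has residue field $k$, ramification index $e$ and inertia degree $f$. We write $\psi$ for Herbrand functions. The cyclotomic character has Hodge--Tate weight $1$.

\noindent$\bullet$ A \emph{$T$-adic point} of a complete noetherian local $\BF$-algebra is a local homomorphism to $\BF'[[T]]$, with $\BF'/\BF$ finite. The kernels of the $T$-adic points are Zariski dense, since they include the maximal ideal and all primes of dimension one.

\noindent$\bullet$ Our assertions are insensitive to finite extensions of $\CO$, and we make such extensions freely.

\section{Background on ramification and Breuil--Kisin modules}\label{s:back}

\subsection{Ramification}
For a finite extension $K'/K$ one has $G_K^t\cap G_{K'}=G_{K'}^{\psi_{K'/K}(t)}$, and $G_K^t\subset G_{K'}$ for large $t$. Hence a bound on the depth over one of the two fields gives a bound over the other, independent of the representation.

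If $\bL/\bK$ is a finite Galois extension of local fields with group $G$, its different satisfies
\begin{equation}\label{diff}
\ord_{\bK}\mathfrak d_{\bL/\bK}=\int_{-1}^{\infty}\Big(1-\frac1{|G^t|}\Big)\,dt ,
\end{equation}
cf.\ \cite[Ch.~IV]{Se}. In particular, this number is at most $w+1$ if the depth is $\leq w$.

We use the following two bounds.

\begin{theorem}\label{bounds}
\begin{enumerate}
\item[(i)] {\rm(\cite[Thm.~A]{Fo85})} A flat $G_K$-module killed by $p^n$ has depth $\leq e\big(n+\frac1{p-1}\big)$.
\item[(ii)] {\rm(\cite[Thm.~1.1]{CL})} If $L$ is a stable $\BZ_p$-lattice in a semi-stable representation with weights in $[0,r]$, then the depth of $L/pL$ is bounded in terms of $K$ and $r$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{ssdepth}
Fix a finite extension $K'/K$ and an interval $[a,b]$. Let $B$ be a complete noetherian local $\CO$-algebra with finite residue field, and let $\rho\colon G_K\to\GL_d(B)$. Assume that there are points $x\colon B\to\bar\BZ_p$ with $\bigcap\ker x=0$ such that each $\rho_x$ is semi-stable over $K'$, with weights in $[a,b]$. Then the depth of $\rho\bmod\varpi$ is bounded in terms of $K'/K$ and $b-a$.
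\end{lemma}

\begin{proof}
By compactness, every power $\mathfrak m_B^N$ contains the intersection $I$ of finitely many of the kernels. Then $(B/I)^d$ is a lattice in a representation which is semi-stable over $K'$. Its reduction modulo $p$ surjects onto $(B/(\varpi,\mathfrak m_B^N))^d$. Tate twists are tame modulo $p$, so Theorem \ref{bounds}(ii) gives a bound independent of $N$.
\end{proof}

\subsection{The Kummer tower}
Choose a uniformizer $\pi_0$ of $K$ and elements $\pi_s$ with $\pi_{s+1}^p=\pi_s$. Set
$$K_s=K(\pi_s),\qquad K_\infty=\bigcup K_s,\qquad G_\infty=G_{K_\infty},\qquad e_s=ep^s .$$
The sequence $u_s=(\pi_s,\pi_{s+1},\ldots)$ is an element of the tilt of $\mathbb C_p$. Let $\bK_s=k((u_s))$.

The extension $K_\infty/K_s$ is arithmetically profinite, i.e., $G_{K_s}^tG_\infty$ is open for all $t$. The theory of the field of norms identifies $G_\infty$ with $G_{\bK_s}$, and gives
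\begin{equation}\label{norms}
G_\infty\cap G_K^t=G_{\bK_0}^{\psi_{K_\infty/K}(t)} ,
\end{equation}
cf.\ \cite[\S3.3]{Wi}.

\begin{lemma}\label{tower}
\begin{enumerate}
\item[(i)] If a $G_K$-module has depth $\leq v$, then for every $s$ it has depth $\leq w:=\psi_{K_\infty/K}(v)$ as a $G_{\bK_s}$-module.
\item[(ii)] Given $s$ and $v'$, there is $m\geq s$ such that every $G_\infty$-equivariant map between $G_{K_s}$-modules of depth $\leq v'$ is $G_{K_m}$-equivariant.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s=0$, (i) follows from \eqref{norms}. The map $x\mapsto x^{p^s}$ is a $G_\infty$-equivariant isomorphism $\bK_s^{\rm sep}\to\bK_0^{\rm sep}$ which takes $k[[u_s]]$ onto $k[[u_0]]$. Hence all the fields $\bK_s$ define the same filtration on $G_\infty$.

For (ii), choose $t>v'$. The map is equivariant for $G_{K_s}^tG_\infty$. This group is open and contains $G_\infty$, hence contains some $G_{K_m}$.
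\end{proof}

\subsection{Breuil--Kisin modules}
Fix $s$. Let $\fS=W(k)[[u]]$, with its Frobenius $\varphi(u)=u^p$, and let $\fS_n=\fS/p^n$. We identify $\fS_1[1/u]$ with $\bK_s$. Let $\CO_\CE$ be the $p$-adic completion of $\fS[1/u]$, and let $\CO^{\rm ur}$ be its strict henselization. The functors
$$D(U)=(U\otimes\CO^{\rm ur})^{G_\infty},\qquad \bV(M)=(M\otimes\CO^{\rm ur})^{\varphi=1}$$
are inverse exact tensor equivalences between finite $\BZ_p[G_\infty]$-modules and \'etale $\varphi$-modules of finite length over $\CO_\CE$, cf.\ \cite{Fo90}.

Let $E_s(u)$ be the Eisenstein polynomial of $\pi_s$ over $W(k)$. It has degree $e_s$. Let ${\rm BK}_s$ be the category of finitely generated $\fS$-modules $\fM$ which are killed by a power of $p$, have no $u$-torsion, and carry a semi-linear endomorphism $\varphi$ such that
$$E_s\,\fM\subset\fS\,\varphi(\fM).$$

\begin{theorem}[Kisin {\cite[\S2.3]{Ki06}}, comp.\ {\cite[\S1.1]{Ki09}}]\label{kisin}
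There is an exact equivalence $\fM\mapsto\CG(\fM)$ from ${\rm BK}_s$ to the category of finite flat commutative $O_{K_s}$-group schemes of $p$-power order. There is a functorial isomorphism of $G_\infty$-modules
$$\CG(\fM)(\bar K)\simeq\bV(\fM[1/u])(1).$$
\end{theorem}

\section{Lattices of bounded height}\label{s:latt}

\subsection{The construction of the lattice}
In this subsection $\bK=k((u))$, and $\bL/\bK$ is a finite Galois extension of depth $\leq w$, with group $G$. We fix $n\geq1$ and an integer $c\geq w+1$, and set
$$C=c\,p^{2n-2},\qquad h=(p+1)C .$$
Let $\CC$ be the finite \'etale $\fS_n[1/u]$-algebra with $\CC/p=\bL$. It carries commuting actions of $G$ and $\varphi$. We write $\Tr=\sum_{\sigma\in G}\sigma$.

\begin{lemma}\label{almost}
There is a finite $\fS_n$-subalgebra $B\subset\CC$, stable under $G$ and $\varphi$, with $B[1/u]=\CC$ and $\Tr(B)\subset\fS_n$. It contains finitely many elements $x_i,y_i$ and an element $t$ such that
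\begin{equation}\label{idem}
\sum_i y_i\,\sigma(x_i)=\delta_{\sigma,1}\,u^C\quad(\sigma\in G),\qquad\quad \Tr(t)=u^C .
\end{equation}
For $n=1$ one can take $B=O_\bL$.
\end{lemma}

\begin{proof}
By \eqref{diff}, $u^c$ lies in the different $\mathfrak d$. Let $(a_i)$ be a basis of $O_\bL$ over $O_\bK$, and let $(b_i)$ be $u^c$ times the dual basis for the trace form. Then $b_i\in O_\bL$ and $\sum b_i\sigma(a_i)=\delta_{\sigma,1}u^c$. Since $\Tr(\mathfrak d^{-1})=O_\bK$, there is also $t_0\in O_\bL$ with $\Tr(t_0)=u^c$.

We pass to $W=W_n(O_\bL)$. If $z\in W$ has first component $z_0$, then
\begin{equation}\label{teich}
z^{p^{n-1}}=[z_0]^{p^{n-1}} .
\end{equation}
Indeed, $z-[z_0]$ lies in the ideal $VW$, which contains $p$ and whose $n$-th power is zero. In $W\otimes_\BZ W$, write
$$\Big(\sum_i[a_i]\otimes[b_i]\Big)^{p^{n-1}}=\sum_j x'_j\otimes y'_j .$$
Applying the ring homomorphism $x\otimes y\mapsto\sigma(x)y$ and then \eqref{teich}, we find $\sum y'_j\sigma(x'_j)=\delta_{\sigma,1}[u]^{cp^{n-1}}$. Similarly, put $\theta=\Tr[t_0]$ and $t'=\theta^{p^{n-1}-1}[t_0]$. Then $\Tr(t')=\theta^{p^{n-1}}=[u]^{cp^{n-1}}$.

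The last ghost component defines a ring homomorphism
$$\omega\colon W_n(\bL)\longrightarrow\CC,\qquad (z_0,\ldots,z_{n-1})\longmapsto\sum_j p^j\,\tilde z_j^{\,p^{n-1-j}},$$
where the $\tilde z_j$ are arbitrary lifts. It is functorial in $\CC$. Hence it commutes with $G$ and with Frobenius, and it maps $W_n(O_\bK)$ into $\fS_n$. Also $\omega([u])=u^{p^{n-1}}$.

Let $B=\fS_n\cdot\omega(W)$. The images of $x'_j,y'_j,t'$ satisfy \eqref{idem}, and $\Tr(B)\subset\fS_n$. The $V$-filtration shows that $W$ is finite over $W_n(O_\bK)$, so $B$ is finite over $\fS_n$. Finally, the image of $B[1/u]$ in $\bL$ is $\bK\cdot\bL^{p^{n-1}}$, which equals $\bL$ by separability. Since $p$ is nilpotent, $B[1/u]=\CC$.
\end{proof}

\begin{proposition}\label{lattice}
Let $U$ be a finite $\BZ/p^n[G]$-module. There is a finitely generated $\varphi$-stable $\fS$-submodule $\fM\subset D(U)$ with $\fM[1/u]=D(U)$ and
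$$u^h\,\fM\subset\fS\,\varphi(\fM).$$
For $n=1$ one can take $\fM=(U\otimes O_\bL)^G$.
\end{proposition}

\begin{proof}
We have $D(U)=(U\otimes\CC)^G$. Let $N\subset U\otimes\CC$ be the $B$-submodule generated by $U$, and let $\fM=N^G$. Then $\fM$ is finitely generated and $\varphi$-stable, and $\fM[1/u]=D(U)$.

For $z\in N$, \eqref{idem} gives $u^Cz=\sum y_i\Tr(x_iz)\in B\fM$. The elements of $U$ are fixed by $\varphi$. Applying $\varphi$ to the inclusion $u^CU\subset B\fM$, we therefore obtain
$$u^{pC}N\subset B\,\varphi(\fM).$$
Let $z\in\fM$ and write $u^{pC}z=\sum\beta_j\varphi(z_j)$, with $\beta_j\in B$ and $z_j\in\fM$. We multiply by $t$ and take the trace. This gives $u^hz=\sum\Tr(t\beta_j)\varphi(z_j)$, and $\Tr(t\beta_j)\in\fS_n$.
\end{proof}

An Eisenstein polynomial need not kill a module killed by $u^h$, however large its degree. We therefore modify the lattice. Define integers $k_j$ by
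\begin{equation}\label{kj}
k_{n-1}=0,\qquad k_{j-1}=pk_j+h\quad(0\leq j\leq n-1).
\end{equation}

\begin{corollary}\label{modified}
The $\varphi$-stable lattice $\fM'=\sum_{j=0}^{n-1}p^ju^{k_j}\fM$ satisfies
$$(p,u^{k_{-1}})\,\fM'\subset\fS\,\varphi(\fM').$$
\end{corollary}

\begin{proof}
The right hand side contains $p^ju^{pk_j+h}\fM=p^ju^{k_{j-1}}\fM$ for $0\leq j\leq n-1$. The terms with $j\geq1$ generate $p\fM'$, since $p^n\fM=0$. The term with $j=0$ contains $u^{k_{-1}}\fM'$.
\end{proof}

\subsection{The converse to Fontaine's bound}

\begin{proof}[Proof of Theorem \ref{ThmC}]
We may increase $v$ so that $\mu_{p^n}$ has depth $\leq v$. Let $w=\psi_{K_\infty/K}(v)$, and define $k_{-1}$ by \eqref{kj}. Choose $s$ with $e_s\geq k_{-1}$, so that $E_s\in(p,u^{k_{-1}})$.

Let $V$ be killed by $p^n$ and of depth $\leq v$. By Lemma \ref{tower}(i), $U=V(-1)$ has depth $\leq w$ over $\bK_s$. By Corollary \ref{modified}, the lattice $\fM'\subset D(U)$ is an object of ${\rm BK}_s$. Theorem \ref{kisin} yields a $G_\infty$-equivariant isomorphism
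$$\CG(\fM')(\bar K)\simeq V .$$
By Theorem \ref{bounds}(i), both sides have depth at most $\max\{e_s(n+1),\psi_{K_s/K}(v)\}$ over $K_s$. By Lemma \ref{tower}(ii), the isomorphism is $G_{K_m}$-equivariant, for an $m$ which does not depend on $V$. We take $K'=K_m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorC}]
The condition is sufficient by Theorem \ref{bounds}(i). For the converse, apply Theorem \ref{ThmC} to the modules $\BF_p[\Gal(L/K)]$, where $L$ runs through the finite Galois subextensions.
\end{proof}

\section{Barsotti--Tate liftings}\label{s:BT}

In this section $A=\BF[[T]]$, and $V$ is a free $A$-module of rank $d$ with an action of $G_K$ of depth $\leq v$. We assume that $k$ embeds into $\BF$. We fix an integer $c\geq\psi_{K_\infty/K}(v)+1$ and set $H=(2p+1)c$.

\subsection{The Frobenius matrices}
Fix $s$. Let $U_m=(V/T^mV)(-1)$, and set
$$\fM_m=(U_m\otimes_{\BF_p}O_{\bK_s^{\rm sep}})^{G_\infty},\qquad \fM=\varprojlim\fM_m .$$
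Then $\fM$ is a module over $\fS_A=(k\otimes_{\BF_p}A)[[u]]$, and $\varphi$ acts on it $A$-linearly.

\begin{lemma}\label{free}
The $\fS_A$-module $\fM$ is free of rank $d$. Moreover,
$$u^c\fM_m\subset\fM/T^m\fM\subset\fM_m,\qquad u^H\fM\subset\fS_A\,\varphi(\fM).$$
\end{lemma}

\begin{proof}
By left exactness of invariants and of inverse limits, the sequence $0\to\fM\xrightarrow{T^m}\fM\to\fM_m$ is exact. Hence $\fM$ has no $T$-torsion, $\fM/T^m\fM$ injects into $\fM_m$, and $\fM$ is $T$-adically complete.

Let $m'\geq m$, and let $\bL$ be the splitting field of $U_{m'}$ over $\bK_s$. An element $z\in\fM_m$ lifts to some $z'\in U_{m'}\otimes O_\bL$. With $t$ as in Lemma \ref{almost} for $n=1$, the element $\Tr(tz')\in\fM_{m'}$ lifts $u^cz$. The modules $\fM_{m'}$ are compact, so $u^cz$ lifts to $\fM$. This proves the first pair of inclusions.

In particular, $\fM/T\fM$ is a lattice in $D(U_1)$, hence is free of rank $d$ over $(k\otimes\BF)[[u]]$. It follows that $\fM$ is free of rank $d$.

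By Proposition \ref{lattice}, $u^{(p+1)c}\fM_m\subset\fS_A\varphi(\fM_m)$. Also $u^{pc}\varphi(\fM_m)\subset\varphi(\fM/T^m\fM)$. This gives the last inclusion modulo $T^m$ for all $m$, and we conclude by Krull's intersection theorem.
\end{proof}

We decompose $\fM=\bigoplus_{i\in\BZ/f}\fM^{(i)}$ according to the embeddings $k\to\BF$, numbered so that $\varphi$ maps $\fM^{(i-1)}$ to $\fM^{(i)}$. After a choice of bases, $\varphi$ is given by matrices $\Phi_i\in M_d(A[[u]])$ for which $u^H\Phi_i^{-1}$ is integral. Since $u$ is a prime element of $A[[u]]$,
\begin{equation}\label{det}
\det\Phi_i=\text{unit}\cdot u^{N_i},\qquad 0\leq N_i\leq dH .
\end{equation}
The bound on $N_i$ is independent of $s$.

\begin{lemma}\label{factor}
Let $\Delta(x)=\diag(x,1,\ldots,1)$. Let $\Phi\in M_d(A[[u]])$ with $\det\Phi=\text{\rm unit}\cdot u^N$. Then
$$\Phi=P_0\,\Delta(u)\,P_1\cdots\Delta(u)\,P_N,\qquad P_j\in\GL_d(A[[u]]).$$
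\end{lemma}

\begin{proof}
Let $N>0$. Then $\Phi\bmod u$ is a singular matrix over the discrete valuation ring $A$, so its kernel contains a primitive vector. Hence there is $P\in\GL_d(A)$ such that the first column of $\Phi P$ is divisible by $u$. Write $\Phi P=\Phi'\Delta(u)$ and apply induction to $\Phi'$.
\end{proof}

\subsection{The construction of the lifting}

\begin{theorem}\label{lifting}
\begin{enumerate}
\item[(i)] There is a finite extension $K'/K$, depending only on $K$, $v$ and $d$, such that, after enlarging $\CO$, the restriction of $V$ to $G_{K'}$ is the reduction modulo $\varpi$ of a Barsotti--Tate family $\tilde V$.
\item[(ii)] Let $d=2$, and allow $K'$ to depend also on $V/TV$. Then one can arrange that every specialization of $\tilde V$ to $\bar\BZ_p$ has Hodge--Tate weights $\{0,1\}$ at every embedding of $K'$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Choose $s$ with $e_s\geq dH$. Enlarge $\CO$ so that it contains all conjugates of $O_{K_s}$. The $i$-th component of $E_s$ in $(W(k)\otimes\CO)[u]$ splits as
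$$E_s^{(i)}(u)=\prod_{j=1}^{e_s}(u-\alpha_{ij}),\qquad\alpha_{ij}\in\varpi\CO .$$
We factor each $\Phi_i$ as in Lemma \ref{factor}. Let $\tilde A=\CO[[T]]$, and lift the invertible factors to matrices $\tilde P_{ij}\in\GL_d(\tilde A[[u]])$. Since $N_i\leq e_s$, we can set
\begin{equation}\label{lift}
\tilde\Phi_i=\tilde P_{i0}\,\Delta(u-\alpha_{i1})\,\tilde P_{i1}\cdots\Delta(u-\alpha_{iN_i})\,\tilde P_{iN_i}.
\end{equation}
This matrix lifts $\Phi_i$, and its determinant divides $E_s^{(i)}$. Hence the $\tilde\Phi_i$ define a free $(W(k)\otimes\tilde A)[[u]]$-module $\tilde\fM$ with a Frobenius whose linearization has cokernel killed by $E_s$.

For every open ideal $I\subset\tilde A$, the quotient $\tilde\fM/I$ lies in ${\rm BK}_s$. Let $\tilde V_I=\CG(\tilde\fM/I)(\bar K)$. The functor $\bV$ is exact and commutes with tensoring by finite $\tilde A/I$-modules. Hence $\tilde V_I$ is free of rank $d$ over $\tilde A/I$, and these modules are compatible for varying $I$. Their limit $\tilde V$ is a Barsotti--Tate family over $K_s$.

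By Lemma \ref{free} and Theorem \ref{kisin}, there is a $G_\infty$-equivariant isomorphism $\tilde V/\varpi\simeq V$. Both sides have depth at most $\max\{2e_s,\psi_{K_s/K}(v)\}$ over $K_s$. We conclude by Lemma \ref{tower}(ii).

(ii) We first replace $K$ by a finite extension such that $G_K$ acts trivially on $U_1$ and $2(p-1)$ divides $e$, and we adjust $v$ and $c$ accordingly. Choose $s$ with $e_s\geq4pc$.

We now have $\fM_1=U_1\otimes k[[u]]$. Let $b_i$ be the colength of the $i$-th component of $\fM/T\fM$ in that of $\fM_1$. Then $0\leq b_i\leq2c$ by Lemma \ref{free}. Since $\varphi(\fM_1)$ generates $\fM_1$, the exponents in \eqref{det} are
$$N_i=pb_{i-1}-b_i .$$
Let $a=e_s/(2(p-1))$. We multiply the two basis vectors of $\fM^{(i)}$ by $u^{a-b_i}$ and $u^a$, respectively. This does not change $\fM[1/u]$, and it replaces $\Phi_i$ by
$$\Phi'_i=u^{e_s/2}\,\Delta(u^{b_i})\,\Phi_i\,\Delta(u^{-pb_{i-1}}).$$
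These matrices are integral because $e_s/2\geq2pc$, and $\det\Phi'_i=\text{unit}\cdot u^{e_s}$. We apply the construction of (i) to them. Then all roots $\alpha_{ij}$ occur in \eqref{lift}, so $\det\tilde\Phi_i=\text{unit}\cdot E_s^{(i)}$.

Let $\tilde V_x$ be a specialization. It is the Tate module of a $p$-divisible group, hence is crystalline with weights in $\{0,1\}$. By the formula for $\det\tilde\Phi_i$, the character $\det\tilde V_x$ agrees on $G_\infty$ with an unramified twist of the cyclotomic character. Restriction to $G_\infty$ is fully faithful on crystalline representations \cite[Cor.~2.1.14]{Ki06}, so they agree on $G_{K_s}$. Hence the two weights at each embedding have sum $1$.
\end{proof}

\section{Deformation spaces of bounded depth}\label{s:def}

\subsection{Recollections on the Emerton--Gee stack}
Let $\CX_K$ be the stack of \'etale $(\varphi,\Gamma)$-modules of rank $d$ over $\Spf\CO$. We use the following facts from \cite{EG}.
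\begin{enumerate}
\item[(a)] The $\bar\BF_p$-points of $\CX_K$ are the representations $G_K\to\GL_d(\bar\BF_p)$. The universal lift of $\bar\rho$ defines a morphism $\Spf R\to\CX_K$ (Thm.~1.2.1, \S3.6).
\item[(b)] For every Hodge type $\lambda$ there is a closed substack $\CX_K^\lambda$ whose pullback to $\Spf R$ is $\Spf R^\lambda$. Its special fiber $\bar\CX_K^\lambda$ is an algebraic stack of finite type over $\BF$ (Prop.~4.8.10, Thm.~4.8.12).
\item[(c)] For $K'/K$ finite, the restriction morphism $\CX_K\to\CX_{K'}$ is representable and of finite presentation (\S3.7).
\end{enumerate}

For a closed substack $\CY\subset\CX_K\otimes\BF$, write $\Spf R\times_{\CX_K}\CY=\Spf R/J_\CY$ and $Z(\CY)=\Spec R/J_\CY$.

\begin{lemma}\label{algebraic}
If $\CY$ is an algebraic stack of finite type over $\BF$, then $Z(\CY)\subset\bigcup_{\lambda\in\Lambda}Z^\lambda$.
\end{lemma}

\begin{proof}
By the choice of $\Lambda$, the closed substacks $\CY\cap\bar\CX_K^\lambda$, $\lambda\in\Lambda$, together contain all $\bar\BF_p$-points of $\CY$. Hence the product of their ideal sheaves in $\CO_\CY$ is nilpotent. Pulling back to $\Spf R/J_\CY$, we see that a power of the product of the ideals $\ker(R\to R^\lambda/\varpi)$ is contained in $J_\CY$.
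\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{ThmD}]
By Lemma \ref{ssdepth}, there is $v_0=v_0(K,d)$ such that $Z^\lambda\subset Z^{v_0}$ for all $\lambda\in\Lambda$.

Conversely, let $v$ be arbitrary, and let $K'$ be as in Theorem \ref{lifting}(i). Let $R'$ be the framed deformation ring of $\bar\rho|_{G_{K'}}$. Let $\mu$ run through the finitely many Hodge types over $K'$ with weights in $\{0,1\}$, and set
$$\CY_\mu=\CX_K\times_{\CX_{K'}}\bar\CX_{K'}^{\mu}.$$
By (b) and (c), this is a closed substack of $\CX_K\otimes\BF$ which is algebraic and of finite type. The set $Z(\CY_\mu)$ is the inverse image of $\Spec R'^{\mu}/\varpi$ in $\Spec R$.

Let $x\colon R^v/\varpi\to\BF'[[T]]$ be a $T$-adic point. By Theorem \ref{lifting}(i), after enlarging $\BF'$, the induced homomorphism $R'\to\BF'[[T]]$ lifts to a homomorphism $R'\to\CO'[[T]]$ all of whose $\bar\BZ_p$-points are crystalline with weights in $\{0,1\}$. These points are Zariski dense in the integral scheme $\Spec\CO'[[T]]$. Hence the lift factors through some $R'^\mu$, and $x$ lies in $Z(\CY_\mu)$.

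The $T$-adic points are dense in $Z^v$. Lemma \ref{algebraic} therefore gives
$$Z^v\subset\bigcup_\mu Z(\CY_\mu)\subset\bigcup_{\lambda\in\Lambda}Z^\lambda\subset Z^{v_0}.$$
This proves the asserted equality. The union is non-empty by the choice of $\Lambda$. For regular $\lambda$, a non-zero $R^\lambda$ is flat and equidimensional of relative dimension $d^2+[K:\BQ_p]d(d-1)/2$ over $\CO$, cf.\ \cite[Thm.~3.3.8]{Ki08}. This gives the dimension.

The chain of inclusions also shows (i)$\Rightarrow$(iv)$\Rightarrow$(ii), and (ii)$\Rightarrow$(i) is trivial. Finally, (i)$\Rightarrow$(iii) is Theorem \ref{lifting}, and (iii)$\Rightarrow$(i) follows from Theorem \ref{bounds}(i).
\end{proof}

\subsection{Consequences}
The first consequence says that the analogue of Sen's theorem fails in every dimension $d\geq2$, over every $K$.

\begin{corollary}
Let $d\geq2$, and let $\bar\rho\colon G_K\to\GL_d(\BF)$ be absolutely irreducible. Then $\bar\rho$ has a lift to some $\BF'[[T]]$ which has finite depth and infinite inertia image.
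\end{corollary}

\begin{proof}
Fix a Frobenius element $g\in G_K$. Let $Z\subset Z^{v_0}$ be defined by $\det\rho(g)=\det\bar\rho(g)$. By Theorem \ref{ThmD}, $\dim Z\geq d^2$.

Suppose that a $T$-adic point $\rho$ of $Z$ has finite inertia image. Then a power of $\rho(g)$ centralizes the image, hence is a scalar, and this scalar has finite order by the determinant condition. So $\rho$ has finite image and constant traces. If this held for all $T$-adic points, $Z$ would lie over the closed point of the unframed deformation space. That fiber has dimension $d^2-1$, a contradiction.
\end{proof}

\begin{corollary}\label{closefields}
Let $\bK$ be any local field with residue field $\BF_{p^f}$ and absolute ramification index $e\leq\infty$. For every $\bar\rho\colon G_\bK\to\GL_d(\BF)$, the framed deformation ring of depth $\leq v$ satisfies
$$\dim R^v/\varpi\ \leq\ d^2+f\cdot\min\{e,\lfloor v\rfloor+1\}\cdot\frac{d(d-1)}2 .$$
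\end{corollary}

\begin{proof}
Let $m=\lfloor v\rfloor+1$. If $e\leq m$, apply Theorem \ref{ThmD}. Otherwise let $K$ be a $p$-adic field with the same residue field and with ramification index $m$. The rings of integers of $\bK$ and $K$ are isomorphic modulo the $m$-th powers of their maximal ideals. By Deligne \cite{De}, there is an isomorphism $G_\bK/G_\bK^m\simeq G_K/G_K^m$ respecting the upper numbering. Now apply Theorem \ref{ThmD} to $K$.
\end{proof}

\section{Application to number fields}\label{s:glob}

\subsection{The comparison with crystalline deformation rings}
A complete noetherian local $\CO$-algebra with residue field $\BF$ is finite over $\CO$ if and only if its special fiber has dimension zero.

\begin{proof}[Proof of Theorem \ref{ThmB}]
Choose a basis of the universal deformation and apply Theorem \ref{ThmD} at each place $w\mid p$. For all sufficiently large $v$, we obtain an equality of subsets of $\Spec R_S/\varpi$,
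$$\Spec R_S^v/\varpi=\bigcup_{\lambda\in\prod_w\Lambda(F_w,d)}\Spec R_S^\lambda/\varpi .$$
By Lemma \ref{ssdepth}, the special fiber of any other $R_S^\lambda$ is also contained in the left hand side for large $v$. The theorem follows.
\end{proof}

\subsection{The two-dimensional case}
We use the following theorem of Barnet-Lamb, Gee, Geraghty and Taylor. We refer to \cite[\S1]{BLGGT} for the group $\CG_n$ and for potential diagonalizability.

\begin{theorem}[\cite{BLGGT}]\label{blggt}
Let $p\geq2(n+1)$. Let $M$ be an imaginary CM field with $\zeta_p\notin M$, unramified over its maximal totally real subfield $M^+$ at all finite places. Let $\Sigma$ be a finite set of finite places of $M^+$ which split in $M$, containing those above $p$. Let $\bar r\colon G_{M^+}\to\CG_n(\BF)$ be unramified outside $\Sigma$, with $\bar r^{-1}(\CG_n^0)=G_M$. Assume that its multiplier is the quadratic character $\delta_{M/M^+}$, and that $\bar r|_{G_{M(\zeta_p)}}$ is absolutely irreducible.

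For $w\in\Sigma$ above $p$, fix a potentially diagonalizable component of a crystalline lifting ring of regular weight. For the other $w\in\Sigma$, fix a component of the generic fiber of the lifting ring. Then the universal ring for deformations of $\bar r$ with multiplier $\delta_{M/M^+}$, unramified outside $\Sigma$ and lying on the closures of these components, is finite over $\CO$.
\end{theorem}

This statement combines four results of loc.\ cit. Theorem 4.3.1 gives a lift on the chosen components. By Theorem 4.5.1 this lift becomes automorphic over a finite extension. Theorem 2.3.2 gives finiteness over that extension, and Lemma 1.2.3 descends it.

\begin{proof}[Proof of Theorem \ref{ThmA}]
Let $\rho\colon G_{F,S}\to\GL_2(A)$, $A=\BF'[[T]]$, come from a $T$-adic point of $R_S^v/\varpi$. It suffices to show that $\rho$ has finite image. Indeed, its traces then lie in $\BF'$. Since $R_S^v$ is topologically generated by traces, every $T$-adic point is then constant, and $R_S^v/\varpi$ has dimension zero.

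The character $\det\rho$ has finite conductor at the places above $p$ by hypothesis. It has finite conductor at the other places because $1+TA$ is a pro-$p$ group. By class field theory it has finite image. It remains to show that $r=\ad^0\rho$ has finite image.

For each $w\mid p$, let $F'_w/F_w$ be the extension provided by Theorem \ref{lifting}(ii). Choose an imaginary quadratic field $M_0$ in which all primes below $S$ split and which is not contained in $L=\bar F^{\ker\bar\rho}(\zeta_p)$. Next choose a finite totally real extension $M^+/F$, linearly disjoint from $LM_0$, with the following local properties, cf.\ \cite[Lem.~4.1.2]{CHT}:
\begin{itemize}
\item its completions above $w\mid p$ contain $F'_w$;
\item its completions above the primes ramified in $M_0$ contain $M_0$.
\end{itemize}
Set $M=M^+M_0$, and let $\Sigma$ be the set of finite places of $M^+$ above $S$.

The representation $r$ preserves the trace form, which is symmetric and perfect. Hence $r|_{G_M}$ extends to a homomorphism $G_{M^+}\to\CG_3(A)$ with multiplier $\delta_{M/M^+}$, cf.\ \cite[\S1.1]{BLGGT}. This holds for either parity of $\bar\rho$. Its reduction satisfies the hypotheses of Theorem \ref{blggt} with $n=3$. We check that $r$ lies on components of the required kind.

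Let $w\in\Sigma$ be prime to $p$. The lifting ring at $w$ is flat over $\CO$, cf.\ \cite[Thm.~2.5]{Sh}. Hence the $A$-valued point defined by $r$ lies on the closure of a component of the generic fiber.

Let $w\in\Sigma$ lie above $p$. By Theorem \ref{lifting}(ii), the restriction of $\rho$ to $G_{M^+_w}$ lifts to a family $\tilde\rho$ over $\CO'[[T]]$ whose specializations are crystalline with weights $\{0,1\}$ at every embedding. Then $\ad^0\tilde\rho$ lifts $r$, and its specializations are crystalline with the regular weights $\{-1,0,1\}$. Since $\CO'[[T]]$ is a domain, this family lies on one component of the crystalline lifting ring, and so does its reduction $r$. Two-dimensional Barsotti--Tate representations are potentially diagonalizable \cite[Lem.~4.4.1]{GK}. This property is preserved by symmetric powers and by crystalline twists \cite[\S1.4]{BLGGT}. Hence the component is potentially diagonalizable.

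By Theorem \ref{blggt}, $r|_{G_M}$ is classified by a homomorphism from a finite $\CO$-algebra to $A$. The image of this homomorphism is finite, and therefore so is the image of $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorA}]
(i) By Theorem \ref{ThmA}, a deformation with infinite image has infinite depth at some $w\mid p$. By \eqref{diff}, a finite Galois extension of $F_w$ with $G^t\neq1$ has different of valuation at least $t/2$. Hence the root discriminants are unbounded.

(ii) Let $B$ be the quotient of $R_S$ by the intersection of the kernels of all the deformations in question. By Lemma \ref{ssdepth}, $B/\varpi$ is a quotient of $R_S^v$ for some $v$. By Theorem \ref{ThmA}, $B$ is finite over $\CO$, so it has only finitely many $\bar\BZ_p$-points.
\end{proof}

\begin{remark}
The hypothesis $d=2$ enters through Theorem \ref{lifting}(ii). For $d\geq3$, Barsotti--Tate weights are never regular. Theorem \ref{ThmD} still places every representation of finite depth on a crystalline component of regular weight, but we do not prove that this component is potentially diagonalizable.
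\end{remark}

\end{document}
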